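\documentclass[11pt]{amsart}

\usepackage[a4paper]{geometry}
\usepackage{amsfonts,amssymb,amstext}
\usepackage{enumerate}
\usepackage{titlesec}

\newcommand{\esca}[1]{\langle {#1} \rangle}
\def\Ccal{\mathcal{C}}
\def\Gcal{\mathcal{G}}
\def\Vcal{\mathcal{V}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\wgot{\mathfrak{w}}
\def\Ot{\widetilde{O}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\supp}{supp}

\titleformat{\section}{\bfseries\large}{\thesection{.}}{0.2cm}{}
\titleformat{\subsection}{\bfseries}{\thesubsection{.}}{0.15cm}{}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}[theorem]{Claim}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
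\end{center}

\thispagestyle{empty}

\vspace*{1cm}
\noindent{\bf\LARGE Harmonic functions without critical points\\[1mm] on open Riemannian manifolds}

\vspace*{1cm}

{\small
\noindent {\bf Abstract}\hspace*{0.1cm}
Every connected non-compact smooth Riemannian manifold $M$ of dimension $n\geq 3$ carries a harmonic function whose differential vanishes nowhere. Such functions also satisfy Runge's approximation theorem. This extends to all dimensions the harmonic form of the 1967 theorem of Gunning and Narasimhan on open Riemann surfaces.

In particular, every conductivity equation with smooth, possibly anisotropic, coefficients on a bounded smooth domain of $\R^n$ has a solution with no critical points.

\vspace*{0.1cm}

\noindent{\bf Keywords}\hspace*{0.1cm} Harmonic functions, critical points, Runge approximation.

\vspace*{0.1cm}

\noindent{\bf Mathematics Subject Classification (2020)}\hspace*{0.1cm} 31C12; 35B38, 58J05.
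}

\section{Introduction}\label{sec:intro}

A manifold is called {\em open} if it is connected, non-compact and without boundary, and a smooth function is called {\em noncritical} if its differential has no zeros. Every open manifold carries noncritical functions \cite{Hi}. This paper is about whether they can be chosen harmonic for a given Riemannian metric.

For orientable surfaces the answer is classical. Gunning and Narasimhan \cite{GN} found a holomorphic function without critical points on every open Riemann surface, and its real part is harmonic and noncritical. Forstneri\v c \cite{Fo} extended their theorem, with approximation, to Stein manifolds. This takes care of all K\"ahler metrics on those manifolds.

Much less is known in the absence of a complex structure. Harmonic functions on open Riemannian manifolds obey the Runge theorem of Lax and Malgrange \cite{La,Ma}. Greene and Wu \cite{GW} combined it with general position to embed any such manifold by $2n+1$ harmonic functions (see also \cite{AL3}), and Enciso and Peralta-Salas \cite{EP} used approximation to prescribe level sets of harmonic functions on $\R^n$. However, Runge's theorem gives no control away from the set where one approximates, and nondegenerate critical points of a single function survive small perturbations. Consider then the following questions:
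{\em
\begin{enumerate}
\item[{\sf (Q1)}] Does every open Riemannian manifold carry a noncritical harmonic function?
\item[{\sf (Q2)}] Is this at least true of compact connected Riemannian manifolds with non-empty boundary?
\end{enumerate}
}

The second one also appears in hybrid inverse problems, where one needs solutions of ${\rm div}(\mathsf{a}\nabla u)=0$ with non-vanishing gradient \cite{AC1}. For smooth scalar $\mathsf a,$ they are supplied by the complex geometrical optics solutions of Sylvester and Uhlmann \cite{SU}. On manifolds, that method requires a limiting Carleman weight \cite{DKSU}, and generic metrics in dimension $n\geq 3$ have none \cite{LS}. For general coefficients, Alberti and Capdeboscq \cite{AC2} obtained {\em families} of solutions, of a size depending only on $n,$ whose gradients have no common zero. On the negative side, Alberti, Bal and Di Cristo \cite{ABD} showed that, in dimension three, no boundary datum avoids critical points for all conductivities. To the best of our knowledge, {\sf (Q1)} and {\sf (Q2)} have remained open in every dimension $n\geq 3,$ even for real analytic metrics. We answer both.

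\begin{quote}
{\bf Main Theorem.} {\em Every open Riemannian manifold $M$ of dimension $n\geq 3$ carries a harmonic function without critical points.

Moreover, if $K\subset M$ is compact and $M-K$ has no relatively compact components, then every noncritical harmonic function near $K$ is a uniform limit on $K$ of noncritical harmonic functions on $M.$}
\end{quote}

The metric is only assumed to be $\Ccal^\infty.$ There is no hypothesis on completeness, curvature, orientability or topology. Question {\sf (Q2)} is settled in Corollary \ref{co:compact}. Our method handles one function at a time, and it leaves the following question open:
{\em
\begin{enumerate}
\item[{\sf (Q3)}] Let $2\leq k\leq n.$ If $M$ admits a smooth submersion into $\R^k,$ does it admit a harmonic one?
\end{enumerate}
}

Our construction has a parallel in the work of Alarc\'on and L\'opez on proper minimal surfaces \cite{AL2} (see also \cite{AL1}). To keep a surface out of a cylinder while its domain is enlarged, they cut the added collar into cells. In each cell they make a huge deformation that preserves one well-chosen linear coordinate, and this coordinate alone keeps the surface away from the cylinder where the deformation is not yet dominant. We borrow the splitting into cells. In our setting the surface corresponds to the differential $du,$ the forbidden set being the zero section. The protected coordinate is a directional derivative $Zu.$

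For a general metric one cannot expect harmonic deformations that preserve $Zu$ exactly. We use instead a long chain of high-frequency waves oscillating orthogonally to $Z,$ each one dominant in a thin layer. Waves with complex phase and their correction by Carleman estimates are classical \cite{Ho,DKSU}, and chains of successively dominant waves appear in counterexamples to unique continuation \cite{Pl}. The new point is that the phases can be locked so that, wherever two consecutive waves cancel, the derivative of their sum along $Z$ is positive.

\section{Preliminaries}\label{sec:prelim}

\begin{remark}
From now on $M$ is an open manifold of dimension $n\geq 3$ with a smooth Riemannian metric $\esca{\cdot,\cdot}$ and Laplacian $\Delta.$ The metric is extended complex bilinearly to complex vectors, and $|A|^2=\esca{A,\overline A}.$
\end{remark}

For a compact set $K\subset M$ we write $\|f\|_{1,K}=\max_K(|f|+|\nabla f|).$ A {\em region} is a compact connected $n$-dimensional submanifold of $M$ with smooth boundary. A function is {\em harmonic on a region} $V$ if it is smooth up to $\partial V$ and harmonic in the interior $V^\circ.$ We fix a smooth $\chi:\R\to[0,1]$ with $\chi=1$ on $[-1,1]$ and support in $(-2,2).$

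\subsection{Harmonic approximation}

A compact set $K\subset M$ is {\em Runge} if $M-K$ has no relatively compact components. The Lax--Malgrange theorem states that every function harmonic near a Runge set $K$ is a limit in $\|\cdot\|_{1,K}$ of functions harmonic on $M$ (see \cite{La,Ma,GW}). We also use that $M$ embeds in a Euclidean space by harmonic functions \cite{GW}.

Let $V$ be a region. Given $\sigma\in\Ccal^\infty(V),$ solve $\Delta w=\sigma$ on $V$ with zero boundary values, and extend $w$ to $M$ by a fixed linear extension operator which preserves smoothness and is bounded in $\Ccal^1.$ Call the result $\Gcal\sigma.$ By the $L^p$ estimates \cite[Chapter 9]{GT} and Sobolev's inequality,
\begin{equation}\label{eq:green}
\Delta\Gcal\sigma=\sigma\ \text{ on } V,\qquad \|\Gcal\sigma\|_{\Ccal^1(M)}\leq C_V\|\sigma\|_{L^{2n}(V)}.
\end{equation}

The next lemma is the usual pole-pushing argument.

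\begin{lemma}\label{lem:push}
Let $T\subset M$ be a relatively compact open set, each component of which meets $M-V,$ and let $\sigma\in\Ccal^\infty_c(T).$ Then there are functions $w\in \Ccal_c^\infty(T)$ with $\|\Delta w+\sigma\|_{L^{2n}(V)}$ arbitrarily small.
\end{lemma}
\begin{proof}
Let $h$ be an element of the dual of $L^{2n}(T\cap V)$ which annihilates $\Delta\Ccal_c^\infty(T).$ Extended by zero, $h$ is harmonic in $T$ by Weyl's lemma. It vanishes on $T-V,$ hence everywhere by unique continuation \cite{Ar}. Now apply the Hahn--Banach theorem.
\end{proof}

\subsection{Two linear equations}

Let $x$ be a noncritical function on an open set $\Omega\subset M,$ and let $P,P'\subset\Omega$ be compact sets with $P'\subset P^\circ.$

\begin{lemma}\label{lem:carleman}
Let $\lambda$ be large enough and put $\rho=e^{\lambda x}-1.$ There is $C>0$ such that, for every large $N$ and every $g\in\Ccal^\infty(P^\circ)$ with $|g|\leq e^{N\rho},$ the equation $\Delta w=g$ has a smooth solution in $P^\circ$ with $|w|+|\nabla w|\leq CN^ne^{N\rho}$ on $P'.$
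\end{lemma}
\begin{proof}
H\"ormander's Carleman estimate \cite[Chapter VIII]{Ho} says that, for large $\lambda$ and all $N\geq N_0(\lambda),$
\[
N^{3/2}\|e^{N\rho}v\|_{L^2}\leq C\|e^{N\rho}\Delta v\|_{L^2},\qquad v\in\Ccal_c^\infty(P^\circ).
\]
By duality there is a solution with $\|e^{-N\rho}w\|_{L^2}\leq C\|e^{-N\rho}g\|_{L^2}.$ The pointwise bound follows from interior estimates on balls of radius $1/N,$ where $N\rho$ has bounded oscillation.
\end{proof}

\begin{lemma}\label{lem:transport}
For any $g$ smooth near $P$ there is $w\in\Ccal^\infty(\Omega)$ with $\esca{\nabla x,\nabla w}=g$ on $P.$
\end{lemma}
\begin{proof}
The forward orbit of $\nabla x$ from any $p\in P$ reaches $\Omega-P.$ If $g$ is supported close to $p,$ integrate it along a thin flow box around this piece of orbit, and cut off at the far end, outside $P.$ A partition of unity gives the general case.
\end{proof}

\section{Main Lemma}\label{sec:lemma}

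All the work goes into a single extension step.

\begin{lemma}\label{lem:main}
Let $K\subset M$ be a Runge compact set, let $V$ be a region with $K\subset V^\circ,$ and let $u$ be a noncritical harmonic function near $K.$

Then, for any $\epsilon>0,$ there is a harmonic function $\hat u$ on $V$ such that
\begin{enumerate}[{\sf ({L}1)}]
\item $\|\hat u-u\|_{1,K}<\epsilon,$ and
\item $\hat u$ has no critical points in $V.$
\end{enumerate}
\end{lemma}

The proof has four stages, each of which changes the function on $K$ as little as we wish.

We first give up harmonicity. We extend $u$ to a smooth noncritical function $f$ whose level sets lead out of $V$ from every point where $\Delta f\neq0$ (Claim \ref{cla:drain}). Next we confine $\Delta f$ to finitely many disjoint boxes which stick out of $V$ and have $f$ as a coordinate (Claim \ref{cla:boxes}).

In the third stage we gather $\Delta f$ on thin slabs inside the boxes and expel it through them (Claim \ref{cla:slabs}). The function is harmonic again. It may have critical points, but only within the slabs, and on the boundary of the slabs its derivative along a certain vector field $Z$ is positive.

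Finally, we add a harmonic function that is huge inside the slabs and negligible outside, and show that the sum is noncritical (Claim \ref{cla:waves}).

\subsection{Draining the level sets}

\begin{claim}\label{cla:drain}
There are an open set $M'\supset V$ and a noncritical $f\in\Ccal^\infty(M'),$ with $\|f-u\|_{1,K}$ arbitrarily small, such that every point of $V\cap\supp\Delta f$ is joined to $M'-V$ by a path in $M'-K$ on which $f$ is constant.
\end{claim}

\begin{proof}
By the Lax--Malgrange theorem we may assume that $u$ is harmonic on $M.$ Adding a small generic combination of the components of a harmonic embedding, we make $u$ a Morse function with no critical points on $\partial V.$ Since $K$ is Runge, the critical points in $V$ can be joined to $\partial V$ by disjoint arcs in $V-K.$ Pushing $\partial V$ inwards along these arcs, we get a region $D$ such that $K\subset D^\circ\subset D\subset V^\circ,$ $u$ is noncritical on $D,$ and $V-D^\circ$ is a collar of $\partial D.$ After another generic addition, $u|_{\partial D}$ is a Morse function.

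Say that $p\in\partial D$ {\em drains} if the level set of $u$ through $p$ contains points of $M-D$ arbitrarily close to $p.$ Regular points of $u|_{\partial D}$ drain. Near a critical point $p$ of $u|_{\partial D}$ there are coordinates $(z,u)\in\R^{n-1}\times\R$ in which
\[
D=\{\pm(u-u(p))\leq q(z)\},
\]
where $q$ is a nondegenerate quadratic form. Such a point drains unless $q$ is positive definite. In all these cases, draining is determined by $u|_{\partial D}$ and the sign of the normal derivative of $u.$

At each point where $q$ is positive definite, enlarge $D$ by replacing $q$ with $G\circ q.$ Here $G$ is smooth, $G(\xi)\geq \xi,$ and, for a small $c>0,$ we have $G=c$ on $(-\infty,c/2],$ $G'>0$ on $(c/2,\infty),$ and $G(\xi)=\xi$ for $\xi\geq2c.$ The new region, still called $D,$ has the properties listed above for $D$. Its boundary contains finitely many disjoint closed discs $E_i$ on which $u$ equals a constant $c_i,$ and all other boundary points drain.

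We now attach a thin finger to each disc, in the spirit of the exposing of boundary points in \cite{FW}. Choose a collar $\partial D\times(-1,3)\subset M,$ with second coordinate $t,$ in which $D$ and $V$ are given by $t\leq 0$ and $t\leq1.$ Take coordinates $z$ on $\partial D$ centered at an interior point $p_i$ of $E_i.$ For small $r>0,$ let $D_r$ be the union of $D$ and the cylinders $\{|z|\leq r,\ 0\leq t\leq 2\},$ with their edges rounded by fixed profiles scaled by $r.$ We round them so that $\partial_t$ nowhere points strictly into $D_r.$ Let $u_r$ be the harmonic function on $D_r$ which equals $u$ on $\partial D_r\cap\partial D$ and $c_i$ on the boundary of the $i$-th finger. The functions $u_r-u$ are uniformly bounded on $D$ and vanish on $\partial D$ outside shrinking neighborhoods of the $p_i.$ Hence $u_r\to u$ in $\Ccal^1$ on compact subsets of $D-\bigcup_i\{p_i\}.$

\smallskip
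{\em For small $r,$ the function $u_r$ is noncritical on $D_r.$} Otherwise there are critical points $q_r,$ for a sequence $r\to0,$ converging to a point of some segment $\{p_i\}\times[0,2].$ Choose the sign so that $\pm(u-c_i)>0$ in $D^\circ$ near $p_i,$ and put $v_r=\pm(u_r-c_i).$ By the $\Ccal^1$ convergence, $v_r\geq0$ on a small fixed half-sphere about $p_i.$ By the maximum principle, $v_r>0$ in the part of $D_r^\circ$ that it encloses, finger included.

Dilate the coordinates $(z,t)$ about $q_r$ by the factor $1/\max\{r,{\rm dist}(q_r,p_i)\}$ if $q_r\in D,$ and by $1/r$ otherwise. Along a subsequence, the rescaled metrics converge to a constant one and the domains converge to a domain $U$ of one of four types:
\begin{enumerate}[{\sf (i)}]
\item a lower half-space, the base of the finger having shrunk to a boundary point $o\neq0$;
\item a lower half-space with a half-cylinder attached on top;
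\item a full cylinder;
\item a half-cylinder closed at the top.
\end{enumerate}
Normalize $v_r$ to be $1$ at a fixed point of $U.$ By Harnack's inequality, Carleson's boundary estimate \cite{CFMS} and the Schauder estimates, a subsequence converges in $\Ccal^1$ on compact subsets of $\overline U$ (minus $o$ in case {\sf (i)}). The limit $v$ is positive and harmonic in $U,$ vanishes on $\partial U,$ and has $dv(0)=0.$ Hopf's lemma gives $0\in U.$

Above any cross-section of the finger, $v_r$ is bounded by its maximum on that section. The same holds inside any half-sphere about $p_i$ enclosing the base of the finger. So $v$ is bounded on the upper cylindrical end in cases {\sf (ii)} and {\sf (iii)}. In case {\sf (i)} it is bounded near $o,$ and extends smoothly there by reflection.

The lower end of $U$ is a half-space minus a half-ball, or a half-cylinder. Expand $v$ there in the Dirichlet eigenfunctions $\phi_k$ of the cross-section, with $\phi_1>0.$ Each coefficient is the sum of a growing and a decaying mode. Since $v>0$ and $|\phi_k|\leq C_k\phi_1,$ no coefficient grows faster than the first, so only the first contains a growing mode. Thus on this end $v$ is the sum of a function with bounded gradient and a nonnegative multiple of the first growing mode. That mode is linear or exponential, and is non-increasing in the direction $\partial_t.$

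It follows that the harmonic function $\partial_tv$ is bounded above on $U.$ Also, $\partial_tv\leq0$ on $\partial U.$ Its positive part, extended by zero, is a bounded subharmonic function on $\R^n$ which vanishes on an open cone. The mean value inequality on large balls forces it to be zero. So $\partial_tv\leq 0,$ and $\partial_tv(0)=0$ gives $\partial_tv\equiv0.$ In each of the four cases this is incompatible with $v>0$ and $v|_{\partial U}=0.$ The assertion is proved.

\smallskip
Fix a small $r$ and extend $u_r$ smoothly, without critical points, to a neighborhood of $D_r.$ The points of $\partial D-\bigcup E_i$ still drain for $(D_r,u_r).$ Every other point of $\partial D_r$ is joined to the tip of a finger by a path in $\partial D_r$ on which $u_r$ is constant, and the tips lie outside $V.$ Hence each point of $\partial D_r$ can be joined, within its level set and avoiding $K,$ to a point outside $D_r$ or outside $V.$ As $u_r$ is noncritical, such a path can be deformed to serve all nearby initial points.

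Put $M'=D\cup\{t<3\}.$ A small perturbation of $\partial_t$ gives a vector field $\xi$ with $\xi t=1$ which points strictly out of $D_r$ along $\partial D_r.$ Its reparametrized orbits identify $M'-D_r^\circ$ with $\partial D_r\times[0,1).$ Let $t'$ be the second coordinate. By compactness there is $\eta>0$ such that every point of $\{0\leq t'\leq\eta\}$ is joined, within its level set and avoiding $K,$ to $\{t'>\eta\}$ or to $M'-V.$

Let $\varphi:M'\to D_r\cup\{t'<\eta\}$ be a diffeomorphism which is the identity on $D_r$ and moves the other points backwards along the orbits. Set $f=u_r\circ\varphi.$ Then $\supp\Delta f$ misses $D_r^\circ.$ Given $p\in V-D_r^\circ,$ follow the above path from $\varphi(p)$ for as long as it stays in $\varphi(M'),$ and apply $\varphi^{-1}.$ Since $\varphi^{-1}$ does not decrease $t,$ the resulting path either tends to $t=3$ or ends outside $V.$
\end{proof}

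\subsection{Splitting into boxes}

\begin{definition}
A {\em box} for a function $f$ is a compact set $Q\subset M-K,$ with coordinates $(z_1,\ldots,z_n)$ defined near it, such that
\begin{itemize}
\item $Q=[-1,1]^{n-1}\times I$ for a compact interval $I,$ and $z_n=f,$
\item the face $Q\cap\{z_1=1\}$ is disjoint from $V.$
\end{itemize}
\end{definition}

\begin{claim}\label{cla:boxes}
After a perturbation which is arbitrarily $\Ccal^1$-small on compact subsets of $M',$ the function $f$ of Claim \ref{cla:drain} has finitely many pairwise disjoint boxes whose interiors contain the support of $(\Delta f)|_V.$
\end{claim}

\begin{proof}
Let $S=V\cap\supp\Delta f$ and $c\in\R.$ By Claim \ref{cla:drain}, $S\cap\{f=c\}$ lies in a relatively compact open subset $F$ of $\{f=c\}-K$ with finitely many components, each containing a closed ball $O$ disjoint from $V.$ For a short open interval $J\ni c,$ the flow of $\nabla f/|\nabla f|^2$ embeds $\overline F\times \overline J$ in $M'-K,$ with $f$ as second coordinate. Shrinking $J,$ we ensure that $F\times J$ contains $S\cap f^{-1}(J)$ and that the sets $O\times J$ miss $V.$

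Choose $c_0<\cdots<c_m$ such that $f(V)\subset(c_0,c_m)$ and each $[c_j,c_{j+1}]$ lies in one of these intervals. Call $F_j$ the corresponding set. Any function $\Ccal^1$-close to $f$ may replace $f$ as second coordinate over $F_j\times[c_j,c_{j+1}].$

We first clear the levels $c_j.$ For $0<\delta_2\ll\delta_1\ll1$ put
\[
f_1=f-\sum_j\chi\Big(\frac{f-c_j}{\delta_1}\Big)\frac{(f-c_j)^2\Delta f}{2|\nabla f|^2},\qquad
f_2=f_1-\Gcal\Big(\sum_j\chi\Big(\frac{f-c_j}{\delta_2}\Big)\Delta f_1\Big).
\]
Then $f_1-f=O(\delta_1)$ in $\Ccal^1,$ and $|f_1-c_j|\geq|f-c_j|/2$ on $V.$ Since $\Delta f_1=0$ on $\{f=c_j\},$ \eqref{eq:green} gives $f_2-f_1=o(\delta_2)$ in $\Ccal^1.$ The support $S_2$ of $(\Delta f_2)|_V$ lies in $S,$ and on it $|f-c_j|\geq\delta_2$ for all $j.$ Therefore $f_2$ omits the values $c_j$ on $S_2.$ Using $f_2$ as second coordinate, we get $S_2\subset\bigcup_jF_j\times I_j^\circ$ for some compact intervals $I_j\subset(c_j,c_{j+1}).$

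Each component $F'$ of $F_j$ contains an embedded closed $(n-1)$-cube which has one face in $O$ and fills all but an arbitrarily small part of the volume of $F'.$ To see this, take a tiny cube in $O,$ and cover most of the rest of $F'$ by finitely many disjoint closed coordinate balls. The complement in $F'$ of a face of the cube is connected. So a diffeomorphism of $F'$ fixing that face carries all the balls into the cube, and we take the preimage of the cube.

Let $\psi$ be a cut-off function of the first coordinate, supported in the interiors of these cubes and equal to $1$ off a set of small volume. By \eqref{eq:green}, $f_3=f_2-\Gcal((1-\psi)\Delta f_2)$ is as $\Ccal^1$-close to $f_2$ as we wish. With $f_3$ as second coordinate, the products of the cubes in $F_j$ with $I_j$ are the required boxes for $f_3.$
\end{proof}

\subsection{Confining the critical points to slabs}

The last stage will need the following structure.

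\begin{definition}\label{def:triple}
Let $\Omega\subset M-K$ be open, let $x,y\in\Ccal^\infty(\Omega),$ and let $Z$ be a smooth vector field on $\Omega.$ The triple $(x,y,Z)$ is {\em admissible} if
\begin{enumerate}[{\sf ({a}1)}]
\item $V\cap\{x\geq-1\}$ is compact,
\item $\nabla x$ and $\nabla y$ are orthogonal and vanish nowhere, and
\item $Zx=Zy=0$ and $Z\big(|\nabla x|/|\nabla y|\big)>0.$
\end{enumerate}
\end{definition}

Let $f$ be as in Claim \ref{cla:boxes} and let $Q$ be one of its boxes. Take $\sigma\in\Ccal_c^\infty(Q^\circ)$ with $\sigma=\Delta f$ on $Q\cap V.$ Choose a smooth function $\beta(z_2,\ldots,z_n)>-1$ which exceeds $1$ near the boundary of $[-1,1]^{n-2}\times I$ and is smaller than $z_1$ on $\supp\sigma.$ Then
\begin{equation}\label{eq:s}
s:=z_1-\beta\ \text{ is positive on $\supp\sigma$ and negative on $\partial Q-\{z_1=1\}.$}
\end{equation}
We call the hypersurfaces $\Pi=Q\cap\{z_2={\rm const}\}$ {\em walls}. Since $n\geq3,$ both $s$ and $f=z_n$ belong to the system of coordinates $(s,z_3,\ldots,z_n)$ on a wall.

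\begin{claim}\label{cla:triple}
There is $c_Q>0$ with the following property. Any neighborhood of any wall $\Pi$ contains a relatively compact open set $\Omega$ with an admissible triple $(x,y,Z)$ such that
\begin{enumerate}[{\sf ({b}1)}]
\item $\Pi\cap\supp\sigma\subset\{x>0\},$
\item every component of $\{x>0\}$ meets $M-V,$ and
\item $Zf\geq c_Q|Z|$ on $\Omega.$
\end{enumerate}
\end{claim}

\begin{proof}
We extend $\Pi$ slightly past its boundary when needed. Put $\tau_0=s-\delta z_n$ on $\Pi.$ Here $\delta>0$ is independent of the wall, and so small that the product of $ds$ and $d\tau_0$ in the induced metric lies between $\frac12|ds|^2$ and $2|ds|^2.$ Conditions {\sf (a2)} and {\sf (a3)} are conformally invariant. We may therefore work with a conformal metric for which this product is $1$ on $\Pi.$ In its Fermi coordinates $(p,r),$ $p\in\Pi,$ that metric reads $g_r+dr^2.$ We regard $s,$ $z_3,\ldots,z_n$ and $\tau_0$ as functions of $p.$

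Let $a>0$ be small and put $\theta=r/a.$ Let $\Omega$ be the slab where $p$ is interior to $\Pi$ and $|\theta|<\pi/2.$ We set
\[
X=e^{s/a}\cos\theta,\qquad x=\log X,\qquad y=e^{\tau/a}\sin\theta,
\]
for a function $\tau(p,\theta)$ to be found. For small $a,$ \eqref{eq:s} gives {\sf (a1)} and {\sf (b1)}. Increasing the coordinate $z_1$ of $p$ increases $x$ and leads out of $V,$ which gives {\sf (b2)}.

The gradient of $X$ is a positive multiple of
\[
\Vcal=a\cos\theta\,\nabla^{g_{a\theta}}s-\sin\theta\,\partial_\theta,
\]
and $\Vcal y=0$ as soon as $\Vcal\tau=a\cos\theta.$ By our normalization,
\[
\Vcal\tau_0=a\cos\theta+a^2\theta F(p,\theta,a)
\]
with $F$ smooth up to $a=0.$ View $\Pi$ as a subset of $\R^{n-1}$ by means of $(s,z_3,\ldots,z_n).$ Extend $F$ with compact support in $p.$ Extend $\nabla^{g_r}s$ so that its $s$-component stays positive and it equals $\partial_s$ off a compact set. Let $\varphi_t,$ $t\geq0,$ be the flow of $\Vcal$ on $\R^{n-1}\times[-\pi/2,\pi/2],$ and define
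\[
\tau=\tau_0+a^2\tau_1,\qquad\tau_1=\int_0^\infty(\theta F)\circ\varphi_t\,dt.
\]
Orbits leave $\supp F$ for good in locally uniformly bounded time, so $\tau_1$ is smooth and $\Vcal\tau=a\cos\theta.$ Along the flow, $\tan(\theta/2)$ is multiplied by $e^{-t}.$ Thus $\theta\circ\varphi_t$ and its first two derivatives are $O(e^{-t}).$ By Gronwall's inequality, the first two derivatives of $p\circ\varphi_t$ are $O(e^{Cat}).$ Hence $\tau_1$ is bounded in $\Ccal^2,$ in the variables $(p,\theta),$ uniformly as $a\to0.$

Write $\mathsf A=|ds|^2_{g_0}$ and $\mathsf B=|d\tau_0|^2_{g_0}.$ With errors measured in $\Ccal^1$ in the variables $(p,\theta),$
\begin{align*}
a^2|\nabla X|^2&=e^{2s/a}\big(\mathsf A\cos^2\theta+\sin^2\theta+O(a)\big),\\
a^2|\nabla y|^2&=e^{2\tau/a}\big(\mathsf B\sin^2\theta+\cos^2\theta+O(a)\big).
\end{align*}
In particular {\sf (a2)} holds. Now put
\[
Z=\sin^2\theta\,\partial_s+\zeta\,\partial_{z_n}+\sin\theta\cos\theta\,\partial_r,
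\]
where $\zeta$ is determined by $Z\tau=-\cos^2\theta.$ Then $\zeta=1/\delta+O(a).$ Since $\partial_r=a^{-1}\partial_\theta,$ we find $ZX=Zy=0$ and $Z(s-\tau)=1.$ Consequently,
\begin{align*}
a\,Z\log\frac{|\nabla X|}{|\nabla y|}
&=1+\frac{\sin\theta\cos\theta}2\,\partial_\theta\log\frac{\mathsf A\cos^2\theta+\sin^2\theta}{\mathsf B\sin^2\theta+\cos^2\theta}+O(a)\\
&=\frac{\sin^2\theta}{\mathsf A\cos^2\theta+\sin^2\theta}+\frac{\cos^2\theta}{\mathsf B\sin^2\theta+\cos^2\theta}+O(a).
\end{align*}
This is positive for small $a.$ As $|\nabla x|=|\nabla X|/X,$ condition {\sf (a3)} follows.

Finally, $f=z_n$ on $\{r=0\}.$ So for small $a$ we have $Zf\geq1/\delta-C$ and $|Z|\leq C/\delta$ in the original metric, with $C$ independent of $\delta$ and of the wall. Fixing $\delta<1/(2C)$ at the outset gives {\sf (b3)}.
\end{proof}

\begin{claim}\label{cla:slabs}
There are an admissible triple $(x,y,Z)$ and a harmonic function $v$ on $V,$ with $\|v-f\|_{1,K}$ arbitrarily small, such that
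\begin{enumerate}[{\sf ({c}1)}]
\item all critical points of $v$ lie in $\{x>0\},$ and
\item $Zv>0$ on $V\cap\{x=0\}.$
\end{enumerate}
\end{claim}

\begin{proof}
We work in all the boxes at once, and write $\sigma$ for the sum of the corresponding functions. Thus $\Delta f=\sigma$ on $V.$ Let $b\geq0$ be a smooth function on $\R$ of small period $\eta$ and mean value $1.$ Let $k$ be the periodic solution of $k''=b-1$ with $k(0)=0.$ Then $|k|+|k'|=O(\eta),$ uniformly in $b.$ Hence
\[
f_*=f+k(z_2)\,\sigma/|\nabla z_2|^2
\]
satisfies $\|f_*-f\|_{1,V}=O(\eta)$ and $\Delta f_*=b(z_2)\sigma+O(\eta)$ on $V,$ also uniformly in $b.$

Fix $\eta.$ Apply Claim \ref{cla:triple} in disjoint neighborhoods of the finitely many walls with $z_2\in\eta\Z,$ and regard the result as one admissible triple on the union of the slabs. Then choose $b$ supported so close to $\eta\Z$ that $b(z_2)\sigma$ has compact support in $\{x>0\}$; this is possible by {\sf (b1)}. By {\sf (b2)} and Lemma \ref{lem:push}, there is $w\in\Ccal^\infty_c(\{x>0\})$ with $\|\Delta w+b(z_2)\sigma\|_{L^{2n}(V)}<\eta.$ The function
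\[
v=f_*+w-\Gcal\big(\Delta(f_*+w)\big)
\]
is harmonic on $V,$ and $\|v-w-f\|_{1,V}=O(\eta).$ If $\eta$ was chosen so that this norm is smaller than $\min_V|\nabla f|$ and all the constants $c_Q,$ then {\sf (c1)} and {\sf (c2)} hold.
\end{proof}

\subsection{Removing the critical points}

The next claim completes the proof of Lemma \ref{lem:main}.

\begin{claim}\label{cla:waves}
The function $v$ of Claim \ref{cla:slabs} is a limit in $\|\cdot\|_{1,K}$ of noncritical harmonic functions on $V.$
\end{claim}

\begin{proof}
{\em Step 1: The weight.} Let $P\subset\Omega$ be a compact neighborhood of $P'=V\cap\{x\geq-1\}.$ By {\sf (c2)} there is $\delta\in(0,1/2)$ with $Zv>0$ on $V\cap\{|x|\leq\delta\}.$ Put
\[
\rho=e^{\lambda x}-1,\qquad \mu_0=\frac{|\nabla x|}{|\nabla y|},\qquad\mu=\frac{|\nabla\rho|}{|\nabla y|}=\lambda e^{\lambda x}\mu_0.
\]
Then $Z\rho=0$ and $Z\mu>0.$ For large $\lambda$ we have $\esca{\nabla\rho,\nabla\mu}>0$ on $P.$ Moreover,
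\[
\Gamma:=\frac{\sqrt2\,|\nabla\rho|\,Z\mu}{\esca{\nabla\rho,\nabla\mu}}
=\frac{\sqrt2\,|\nabla x|\,Z\log\mu_0}{\lambda|\nabla x|^2+\esca{\nabla x,\nabla\log\mu_0}}
\]
tends to zero uniformly on $P$ as $\lambda\to\infty.$ Fix $\lambda$ so large that, in addition, Lemma \ref{lem:carleman} applies and
\begin{equation}\label{eq:margin}
Zv>\Gamma\,|\nabla v|\quad\text{on }V\cap\{|x|\leq\delta\}.
\end{equation}

With $\imath=\sqrt{-1},$ define near $P$
\[
A=\nabla\rho+\imath\mu\nabla y,\qquad\gamma=\frac{\mu|\nabla y|^2}{2\esca{A,\nabla\mu}},\qquad B=\imath\nabla y+2\gamma\nabla\mu,\qquad\kappa=\frac{\esca{B,\overline A}}{|A|^2}.
\]
Then $\re\gamma>0,$ and {\sf (a2)} and {\sf (a3)} give
\begin{equation}\label{eq:AB}
\esca{A,A}=\esca{A,B}=\esca{A,Z}=0,\qquad\esca{B,Z}=2\gamma\,Z\mu.
\end{equation}
We shall also use the real linear form $\ell(\zeta)=\im(\overline\gamma\zeta)/\re\gamma$ on $\mathbb C,$ which satisfies $\ell(\imath)=1$ and $\ell(\gamma)=0.$

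The large parameter is $N.$ Set
\[
L=\frac{4\log N}{\min_P\re\gamma},\qquad h=\sqrt{L/N}.
\]
We write $\Ot(\cdot)$ for a bound that holds up to a constant times a fixed power of $\log N.$ All estimates below are uniform on the sets considered.

\smallskip
{\em Step 2: A single wave.} Let $\alpha$ be a smooth real function near $P,$ and let $k_0\geq4$ be an integer. For a constant $m>0$ put $d=\mu-m$ and
\[
\Phi_m=\rho+\imath my+\frac{\imath\alpha}N+\sum_{k\geq1,\ l\geq0,\ k+l\leq k_0}\psi_{kl}\,d^kN^{-l},\qquad\psi_{10}=0.
\]
The complex functions $\psi_{kl}$ will not depend on $m.$ We have
\[
\Delta e^{N\Phi_m}=N^2\mathcal E\,e^{N\Phi_m},\qquad \mathcal E=\esca{\nabla\Phi_m,\nabla\Phi_m}+N^{-1}\Delta\Phi_m.
\]
After differentiating, substitute $m=\mu-d.$ Then $\mathcal E$ becomes a polynomial in $d$ and $N^{-1}$ with constant term $\esca{A,A}=0.$ For $(k,l)\neq(1,0),$ the coefficient of $d^{k-1}N^{-l}$ is $2k\esca{A,\nabla\mu}\psi_{kl}$ plus terms that involve only those $\psi_{k'l'}$ with $k'+l'<k+l,$ or with $k'+l'=k+l$ and $l'<l.$ So the $\psi_{kl}$ can be chosen recursively to cancel all terms of $\mathcal E$ of degree less than $k_0.$ Each $\psi_{kl}$ is a polynomial in the derivatives of $\alpha$ with smooth coefficients, and the $\psi_{k0}$ do not involve $\alpha.$ The first two equations give
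\begin{equation}\label{eq:psi}
\psi_{20}=-\gamma,\qquad\psi_{11}=-\imath\frac{\esca{A,\nabla\alpha}}{\esca{A,\nabla\mu}}-\frac{\Delta\rho+\imath\mu\Delta y-2\gamma|\nabla\mu|^2}{2\esca{A,\nabla\mu}}.
\end{equation}

Put $G=\psi_{11}+L\psi_{30}/4-\kappa.$ We choose $\alpha$ so that
\begin{equation}\label{eq:lock}
\alpha+\mu\,\ell(G)-\frac L4\im\gamma+\arg\gamma=\pi\quad\text{on }P,
\end{equation}
where $|\arg\gamma|<\pi/2.$ By \eqref{eq:psi} and the definition of $\gamma,$ the terms in \eqref{eq:lock} containing $\alpha$ add up to
\[
\alpha-\mu\frac{\esca{\nabla\rho,\nabla\alpha}}{\esca{\nabla\rho,\nabla\mu}}=-\frac{\mu^2\esca{\nabla\rho,\nabla(\alpha/\mu)}}{\esca{\nabla\rho,\nabla\mu}}.
\]
The remaining terms are affine in $L.$ Lemma \ref{lem:transport} therefore gives a solution $\alpha=\alpha_0+L\alpha_1$ with $\alpha_0,\alpha_1$ independent of $N$ and $k_0.$ In particular, the $\psi_{kl}$ and their derivatives are $\Ot(1).$

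Where $|d|\leq2N^{-2/5}$ we now have
\begin{equation}\label{eq:size}
|e^{N\Phi_m}|=e^{N\rho-Nd^2\re\gamma+o(1)},\qquad\nabla\Phi_m=O(1),\qquad\mathcal E=\Ot(N^{-2k_0/5}).
\end{equation}
Where $|d|\leq h$ we have, more precisely,
\begin{align}
N\Phi_m&=N\rho+\imath Nmy+\imath\alpha-N\gamma d^2+N\psi_{30}d^3+\psi_{11}d+\Ot(h^2),\label{eq:phase}\\
N\nabla\Phi_m&=N(A-dB)+\Ot(1).\label{eq:grad}
\end{align}

\smallskip
{\em Step 3: The chain of waves.} Define real numbers $\vartheta_j$ by $\vartheta_1=0$ and
\begin{equation}\label{eq:theta}
\vartheta_j+j(\pi+\vartheta_j-\vartheta_{j+1})=0,\qquad j\geq1.
\end{equation}
Put $d_j=\mu-jh$ and
\[
W_j=\chi(N^{2/5}d_j)\exp\big(\imath\vartheta_j+N\Phi_{jh}\big).
\]
For large $N,$ fewer than $N$ of these functions are not identically zero on $P.$ Where the cut-off is not locally constant, \eqref{eq:size} supplies a factor $\exp(-N^{1/5}\re\gamma).$ Hence $\Delta\sum_jW_j=\Ot(N^{3-2k_0/5})e^{N\rho}.$ If $k_0$ is fixed large enough, Lemma \ref{lem:carleman} yields a real function $w$ such that
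\begin{equation}\label{eq:H}
H=\re\sum_jW_j-w\ \text{ is harmonic in }P^\circ,\qquad|w|+|\nabla w|\leq e^{N\rho-L\re\gamma/4}\ \text{ on }P'.
\end{equation}
In particular $|H|+|\nabla H|=O(N^2e^{N\rho})$ on $P'.$

Let $\chi_0$ be a smooth function of $x$ equal to $1$ for $x\geq-1/2$ and to $0$ for $x\leq-2/3.$ By {\sf (a1)}, $\chi_0H$ extends by zero to a smooth function on $V.$ Its Laplacian is exponentially small in $N.$ Therefore
\[
\hat u=v_N+\chi_0H,\qquad v_N:=v-\Gcal\big(\Delta(\chi_0H)\big),
\]
is harmonic on $V,$ and $v_N\to v$ in $\Ccal^1(V).$ On the compact set $V-\{x>-\delta\},$ which contains $K,$ we have $\hat u\to v$ in $\Ccal^1.$ By {\sf (c1)}, $\hat u$ has no critical points there for large $N.$

\smallskip
{\em Step 4: There are no other critical points.} Suppose that $N$ is large and $\hat u$ has a critical point $p\in V\cap\{x>-\delta\}.$ From now on everything is evaluated at $p.$ Choose $j$ with $jh\leq\mu\leq(j+1)h,$ and put $\wgot=\max\{|W_j|,|W_{j+1}|\}.$

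One of $|d_j|,|d_{j+1}|$ is at most $h/2,$ so $\wgot\geq\frac12e^{N\rho-L\re\gamma/4}$ by \eqref{eq:size}. For every other index $i$ we have $|d_i|\geq h,$ and so $|\nabla W_i|=O(Ne^{-3L\re\gamma/4}\wgot)=O(N^{-2}\wgot).$ By \eqref{eq:grad} and \eqref{eq:H}, the equation $\nabla\hat u=0$ reads
\[
\nabla v_N+N\re\big[(A-d_jB)W_j+(A-d_{j+1}B)W_{j+1}\big]=\Ot(\wgot).
\]
Take its products with $Z$ and with $\overline A.$ In view of \eqref{eq:AB},
\begin{gather}
Zv_N-2N\,Z\mu\,\re\big[\gamma(d_jW_j+d_{j+1}W_{j+1})\big]=\Ot(\wgot),\label{eq:Z}\\
(1-\kappa d_j)W_j+(1-\kappa d_{j+1})W_{j+1}=-\frac{2\esca{\nabla v_N,\overline A}}{N|A|^2}+\Ot(h^2\wgot).\label{eq:A}
\end{gather}

If $x\leq\delta,$ then $Zv_N$ has a positive lower bound, and by \eqref{eq:Z} so does $Nh\wgot.$ If $x\geq\delta,$ then $\wgot$ is exponentially large. In both cases $1/N=O(h\wgot).$ Hence \eqref{eq:A} gives $W_j+W_{j+1}=O(h\wgot)$: the two waves almost cancel. Dividing \eqref{eq:A} by $W_j,$ we get
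\begin{equation}\label{eq:ratio}
\log\Big(-\frac{W_{j+1}}{W_j}\Big)=-\kappa h+\omega+\Ot(h^2),\qquad\omega:=\frac{2\esca{\nabla v_N,\overline A}}{N|A|^2W_j}=O(h).
\end{equation}

Write $d_j=\nu+h/2$ and $d_{j+1}=\nu-h/2,$ with $|\nu|\leq h/2.$ Compute the same quotient from \eqref{eq:phase} and compare with \eqref{eq:ratio}. For some real number
\begin{equation}\label{eq:Y}
Y\equiv Nhy+\vartheta_{j+1}-\vartheta_j-\pi\pmod{2\pi},
\end{equation}
we obtain
\[
\imath Y+2Nh\nu\gamma=hG+3Nh\nu^2\psi_{30}+\omega+\Ot(h^2).
\]
The right-hand side is $\Ot(h),$ so taking real parts shows that $\nu=\Ot(h^2).$ The term with $\nu^2$ is then absorbed in the error. Applying $\ell$ gives
\[
Y=h\,\ell(G)+\ell(\omega)+\Ot(h^2).
\]
Since $jh=\mu+O(h),$ it follows that $jY=\mu\,\ell(G)+j\ell(\omega)+o(1).$

This determines the phase of $W_j.$ Indeed, $j$ is an integer, so \eqref{eq:Y} and \eqref{eq:theta} give $\vartheta_j+jNhy\equiv jY$ modulo $2\pi.$ Also, $Nd_j^2=L/4+o(1).$ By \eqref{eq:phase} and \eqref{eq:lock},
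\begin{equation}\label{eq:arg}
\arg(\gamma W_j)\equiv\arg\gamma+jY+\alpha-\frac L4\im\gamma+o(1)\equiv\pi+j\ell(\omega)+o(1).
\end{equation}

We return to \eqref{eq:Z}, where now $d_jW_j+d_{j+1}W_{j+1}=hW_j+O(h^2\wgot).$ Put
\[
T=2Nh\,Z\mu\,|\gamma|\,|W_j|>0.
\]
As $Nh=\sqrt{NL},$ any term $\Ot(\wgot)$ is $o(T).$ So \eqref{eq:Z} and \eqref{eq:arg} yield
\begin{equation}\label{eq:final}
0=Zv_N+T\big(\cos(j\ell(\omega))+o(1)\big)\geq Zv_N-T|j\ell(\omega)|+T/2,
\end{equation}
where we used $\cos\xi\geq1-|\xi|.$ Finally, $jh\leq\mu,$ $|A|=\sqrt2|\nabla\rho|$ and $|\gamma|^2/\re\gamma=\mu|\nabla y|^2/(2\esca{\nabla\rho,\nabla\mu}).$ Therefore
\[
T|j\ell(\omega)|\leq T\,\frac\mu h\,\frac{|\gamma|}{\re\gamma}\,\frac{2|\nabla v_N|}{N|A||W_j|}
=\frac{4\mu\,Z\mu\,|\gamma|^2}{|A|\re\gamma}\,|\nabla v_N|=\Gamma\,|\nabla v_N|.
\]
Thus \eqref{eq:final} implies $Zv_N-\Gamma|\nabla v_N|+T/2\leq0.$ If $|x|\leq\delta,$ this contradicts \eqref{eq:margin} for large $N.$ If $x\geq\delta,$ it is impossible because $T$ is exponentially large while the other two terms are bounded.

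Hence $\hat u$ is noncritical on $V$ for large $N.$ This proves the claim, and with it Lemma \ref{lem:main}.
\end{proof}

\section{Main results}\label{sec:results}

Noncritical harmonic functions exist near any point of $M$: a suitable component of a harmonic embedding will do. Since a point is a Runge set, both parts of the Main Theorem are contained in the next statement.

\begin{theorem}\label{th:main}
Let $M$ be an open Riemannian manifold of dimension $n\geq3,$ let $K\subset M$ be a non-empty Runge compact set, and let $u$ be a noncritical harmonic function near $K.$

Then, for any $\epsilon>0,$ there is a harmonic function $\hat u:M\to\R$ such that
\begin{enumerate}[{\sf (A)}]
\item $\|\hat u-u\|_{1,K}<\epsilon,$ and
\item $d\hat u$ vanishes nowhere on $M.$
\end{enumerate}
\end{theorem}

\begin{proof}
Let $K_0=K,$ and let $K_1,K_2,\ldots$ be Runge regions exhausting $M$ with $K_{j-1}\subset K_j^\circ.$ Put $u_0=u.$ We construct functions $u_j,$ $j\geq1,$ such that
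\begin{enumerate}
\item[{\sf (a$_j$)}] $u_j$ is harmonic and noncritical near $K_j,$ and
\item[{\sf (b$_j$)}] $\|u_j-u_{j-1}\|_{1,K_{j-1}}<2^{-j-1}\min\{\epsilon,m_0,\ldots,m_{j-1}\},$ where $m_i=\min_{K_i}|\nabla u_i|>0.$
\end{enumerate}
Given $u_{j-1},$ Lemma \ref{lem:main} applied to the set $K_{j-1}$ and the region $K_{j+1}$ provides $u_j.$

By {\sf (b$_j$)}, the sequence converges in $\Ccal^1$ on compact sets to a harmonic function $\hat u$ on $M$ satisfying {\sf (A)}. On $K_i$ we have
\[
|\nabla\hat u|\geq m_i-\sum_{j>i}2^{-j-1}m_i\geq m_i/2>0,
\]
which proves {\sf (B)}.
\end{proof}

\begin{remark}
The function $\hat u$ cannot in general be chosen bounded above or below, since on a parabolic manifold such harmonic functions are constant. The Runge hypothesis cannot be dropped either. For instance, $|p|^{2-n}$ is harmonic and noncritical on a spherical shell about the origin of $\R^n,$ but its nonzero flux prevents approximation by entire harmonic functions.
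\end{remark}

We close with the answer to {\sf (Q2)}.

\begin{corollary}\label{co:compact}
Every compact connected Riemannian manifold of dimension $n\geq3$ with non-empty boundary carries a harmonic function which is smooth and noncritical up to the boundary.

In particular, let $D\subset\R^n,$ $n\geq 3,$ be a bounded domain with smooth boundary, and let $\mathsf a$ be a smooth field of positive definite symmetric matrices on $\overline D.$ Then ${\rm div}(\mathsf a\nabla u)=0$ has a solution $u\in\Ccal^\infty(\overline D)$ whose gradient vanishes nowhere on $\overline D.$
\end{corollary}

\begin{proof}
Attach an open collar to the boundary, extend the metric smoothly, and apply Theorem \ref{th:main}. For the second part, the solutions of the equation are the harmonic functions of the metric $(\det\mathsf a)^{1/(n-2)}\mathsf a^{-1}.$
\end{proof}

\end{document}
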